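\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BZ}{\mathbb Z}\nc{\BQ}{\mathbb Q}
\nc{\BA}{\mathbb A}\nc{\BG}{\mathbb G}
\nc{\bO}{\mathbf O}\nc{\bF}{\mathbf F}\nc{\one}{\mathbf 1}
\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CL}{\mathcal L}\nc{\CS}{\mathcal S}\nc{\CT}{\mathcal T}
\nc{\sD}{\mathsf D}\nc{\sK}{\mathsf K}\nc{\sH}{\mathsf H}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\Gr}{\on{Gr}}\nc{\Rep}{\on{Rep}}\nc{\Sp}{\on{Sp}}\nc{\SOSp}{\on{SOSp}}
\nc{\GL}{\on{GL}}\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\Ad}{\on{Ad}}
\nc{\Sym}{\on{Sym}}\nc{\ch}{\on{ch}}\nc{\sch}{\on{sch}}
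\nc{\la}{\lambda}\nc{\eps}{\varepsilon}

\begin{document}

\title{Gaiotto conjecture for $\Rep_q(\SOSp(2k+1|2n))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Following Gaiotto, Braverman, Finkelberg and Travkin conjectured a geometric realization of the representations of the quantum supergroups $\SOSp(2k+1|2n)$ and $\SOSp(2n+1|2k)$, $k<n$. It uses twisted $D$-modules on the affine Grassmannian of $\Sp(2n)$ with a Fourier--Jacobi equivariance. We prove this conjecture in all ranks and at all irrational levels. The main tool is a recognition theorem for these non-semisimple braided categories, in which rigidity is a conclusion and not a hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gaiotto conjecture of non-cotangent type}
Gaiotto predicted that the representations of a basic classical quantum supergroup can be realized by twisted $D$-modules on an affine Grassmannian. For ordinary quantum groups this is the Fundamental Local Equivalence~\cite{g1}. For generic $q$ it is known for $\GL(M|N)$~\cite{bft1,ty1} and $\on F(4)$~\cite{fty}. According to~\cite{ty2}, the argument of~\cite{bft1} also covers $\SOSp(2k|2k)$ and $\SOSp(2k|2k-2)$. The paper~\cite{ty2} proves an Iwahori version that allows roots of unity.

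All these cases are of cotangent type. The series $\SOSp(2k+1|2n)$ is not: its geometric side involves the Weil representation, and it is left open in~\cite{ty2}. Braverman, Finkelberg and Travkin~\cite{bft2} treated the degenerate, non-quantum category for $k=n$. They stated the quantum equivalences for $k<n$ as their Conjecture~3.1.1.

We prove both parts of this conjecture, for all $0\le k<n$ and all irrational levels (Theorem~\ref{main}). The braided structure on the geometric side is constructed along the way. As far as we know, no case with $k>0$ was known. Rational levels are not treated.

\subsection{Outline of the proof}
The proofs in cotangent type use Zastava spaces and factorizable sheaves. We use neither. We isolate a few properties of a braided category. The main one is a Pieri rule for tensoring with irreducibles whose highest weights have rapidly decreasing coordinates. In~\S\ref{recognition} we show that these properties determine the category. In~\S\ref{geometry} we check them for the geometric category. Euler characteristics of stalks do not see the twisting, so the Pieri rule can be computed at level zero, where Hecke operators are available.

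Several ingredients are adapted from earlier work. Our finite-dimensional models follow Raskin's adolescent Whittaker construction~\cite{r}. The associativity of fusion is a variant of Nadler's criterion~\cite{n}, applied in the Kirillov model of Gaitsgory and Lysenko (see~\cite{g2}). The Hecke computation is the filtration by Wakimoto objects, as in~\cite{ab}. The derivation of the skein relation is modeled on the semisimple theory of Tuba and Wenzl~\cite{tw}, and Lemma~\ref{bubbles} is a form of the admissibility relations of~\cite{wy}. Typical projective objects play a similar role in~\cite{bft1}.

\section{Setup}

\subsection{Weights}
Fix $0\le k<n$ and put $m=n-k$. If $k=0$, all terms involving $\delta_j$ or $H$ below are absent.

Let $\Lambda$ be the lattice with orthogonal basis $\eps_1,\dots,\eps_n,\delta_1,\dots,\delta_k$, where $(\eps_i,\eps_i)=1$ and $(\delta_j,\delta_j)=-1$. The group $W$ acts by signed permutations of the $\eps_i$ and of the $\delta_j$. We write $\la=(a,b;\zeta)$, where $(a,b)\in\BZ^m\times\BZ^k$ are the $\eps$-coordinates and $\zeta\in\BZ^k$ are the $\delta$-coordinates. We have $\la\in\Lambda^+$ if $(a,b)$ and $\zeta$ are partitions. The \emph{size} $|\la|$ is the sum of the absolute values of the coordinates.

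Order the basis as
\[\eps_1,\dots,\eps_m,\ \delta_1,\eps_{m+1},\ \delta_2,\eps_{m+2},\ \dots,\ \delta_k,\eps_n,\]
and let $\la_1,\dots,\la_{n+k}$ be the coordinates in this order. The simple roots are the differences of consecutive basis vectors, together with $\eps_n$. The Casimir eigenvalue is the even integer
\begin{equation}\label{casimir}
C(\la)=(\la,\la+2\rho)=\sum_{i=1}^m\big(a_i^2+(2m+1-2i)a_i\big)+\sum_{j=1}^k\big(b_j^2+b_j-\zeta_j^2+\zeta_j\big).
\end{equation}

Call $\la$ \emph{$N$-steep} if $\la_i\ge(N+\la_{i+1}+\dots+\la_{n+k})^3$ for all $i$. ``For steep $\la$'' means ``for all $N$-steep $\la$, where $N$ is large in terms of the data fixed beforehand''. Such a condition is stable under bounded shifts of $\la$. For fixed $\nu\ne\nu'$, the number $|C(\la+\nu)-C(\la+\nu')|$ tends to infinity with $N$.

\begin{lem}\label{isolation}
Fix $d$ and let $\la$ be steep. If $\nu\in\Lambda^+$, $|\nu|\le|\la|+d$ and $C(\nu)=C(\la)$, then $\nu=\la$.
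\end{lem}

\begin{proof}
Suppose the first difference occurs at the coordinate $i$. Put $\ell=\la_i$, $y=\nu_i$ and $B=N+\sum_{j>i}\la_j$. Then $\ell\ge B^3$ and $\sum_{j\ge i}\nu_j\le\ell+B$. Let $\Sigma$ be the contribution to $C$ of the coordinates $j\ge i$, with the overall sign chosen so that the $i$-th square enters positively. Then $\Sigma(\la)=\ell^2+\varrho\ell+O(B^2)$, where $|\varrho|\le2m$.

Suppose $y\le\ell-2B$. By dominance, $y$ is the largest coordinate entering $\Sigma(\nu)$ with a positive square. Hence
\[\Sigma(\nu)\le(y+2m)(\ell+B)\le\ell^2-(B-2m)\ell<\Sigma(\la).\]
If $y>\ell-2B$, the later coordinates of $\nu$ add up to less than $3B$. Then $\Sigma(\nu)-\Sigma(\la)=(y-\ell)(y+\ell+\varrho)+O(B^2)\ne0$.
\end{proof}

\subsection{Quantum supergroups}\label{qgroups}
We realize $\mathfrak{osp}(2n+1|2k)$ with the $\eps_i$ orthogonal and the $\delta_j$ symplectic, and $\mathfrak{osp}(2k+1|2n)$ with the roles reversed. In both cases we use the simple roots above. For $q$ not a root of unity, $U_q$ is the quantum supergroup~\cite{y} attached to the form $2(\,,)$.

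Let $\Rep_q^\heartsuit$ be the braided category of finite-dimensional $\Lambda$-graded $U_q$-modules in which the parity of a weight vector is the parity of the sum of its symplectic coordinates. (Allowing both parities tensors both sides of Theorem~\ref{main} with super vector spaces.) Let $\Rep_q$ be its bounded derived category.

\subsection{The Gaiotto category}
Let $\bF=\BC(\!(t)\!)\supset\bO=\BC[\![t]\!]$. Let $E=E'\oplus M$ be a symplectic space, where $E'$ has a symplectic basis $e_{\pm1},\dots,e_{\pm m}$ and $M$ has a symplectic basis $w_{\pm1},\dots,w_{\pm k}$. Put $G=\Sp(E)\supset H=\Sp(M)$ and identify $\fg=\Sym^2E$.

The cocharacter $h$ with weight $\pm(2m+1-2i)$ on $e_{\pm i}$ and weight $0$ on $M$ defines a grading $\fg=\bigoplus\fg_i$. We identify $\fg_1=e_mM$ with $M$. Let $f\in\fg_{-2}$ be the sum of the negative simple root vectors of $\mathfrak{sp}(E')$; it has Jordan type $(2m,1^{2k})$. Put
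\[U=\exp\fg_{\ge1},\qquad U^\flat=\exp\big(\fg_1(\bO)\oplus\fg_{\ge2}(\bF)\big),\qquad J=H_\bO\ltimes U^\flat .\]
The functional $\chi(x)=\on{Res}\,(f,x)\,dt$ defines a character of $J$.

Let $\CL$ be the determinant line bundle on $\Gr=G_\bF/G_\bO$, and let $D_\kappa(\Gr)$ be the category of $\CL^\kappa$-twisted $D$-modules. The category of modules over the Weyl algebra $\mathcal W$ of $M_\bF$ is induced from the character of the subgroup $M_\bO\times\BG_a$ of the Heisenberg group, cf.~\cite[\S2.2]{bft2}. Therefore
\[\big(D_\kappa(\Gr)\otimes\mathcal W\text{-mod}\big)^{H_\bO\ltimes U_\bF}\simeq D_\kappa(\Gr)^{J,\chi}=:\sD .\]
The category in~\cite[Conjecture 3.1.1]{bft2} is the subcategory $\CD_\kappa\subset\sD$ of \emph{locally compact} objects. These are the objects that become compact when the $H_\bO$-equivariance is forgotten. Its natural $t$-structure is described in~\S\ref{irreducibles}, and $\CC_\kappa$ denotes the heart.

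\subsection{The main theorem}

\begin{thm}\label{main}
Let $c\in\BC\smallsetminus\BQ$ and $q=\exp(\pi\sqrt{-1}/c)$.

\textup{(a)} For every $\kappa$, fusion is a $t$-exact braided monoidal structure on $\CD_\kappa$.

\textup{(b)} There are braided monoidal equivalences
\[\CC_{1/2+1/c}\simeq\Rep_q^\heartsuit(\SOSp(2k+1|2n)),\qquad \CC_{1/c}\simeq\Rep_q^\heartsuit(\SOSp(2n+1|2k)).\]

\textup{(c)} For $\kappa\notin\BQ$, the category $\CD_\kappa$ is the bounded derived category of $\CC_\kappa$. Thus the equivalences in \textup{(b)} extend to $t$-exact equivalences $\CD_\kappa\simeq\Rep_q$.
\end{thm}

The direction of the braiding is fixed in Lemma~\ref{twist}; the opposite convention replaces $q$ by $q^{-1}$. The proof is completed in~\S\ref{end}.

\subsection{Pieri categories}
We write $\beta$ for a braiding, $\beta^2_{X,Y}=\beta_{Y,X}\beta_{X,Y}$, and $\sK$ for Grothendieck groups. A \emph{twist} is an automorphism $\vartheta$ of the identity functor with $\vartheta_{X\otimes Y}=\beta^2_{X,Y}(\vartheta_X\otimes\vartheta_Y)$.

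\begin{defn}
Let $Q\in\BC^\times$ not be a root of unity. Let $\CC$ be a $\BC$-linear abelian category with objects of finite length and finite-dimensional $\Hom$ spaces. Suppose it has a biexact braided monoidal structure and a twist. We call $\CC$ a \emph{Pieri category with parameter $Q$} if the following hold.

(P1) The irreducibles $X_\la$ are indexed by a set of \emph{labels} in $\Lambda^+$, which contains $0$, $\eps_1$ and all steep weights. We have $X_0=\one$ and $\vartheta_{X_\la}=Q^{C(\la)}$. If $\la$ is zero or steep, then $\Ext^1(X_\la,X_\la)=0$. A label with $a_m=0$ or $\zeta=0$ has $b=\zeta=0$.

(P2) There is an additive map $\ch\colon\sK(\CC)\to\BZ[\Lambda]^W$ such that, for every $X$ and for steep $\la$,
\[[X\otimes X_\la]=\sum_\nu\ch(X)_\nu[X_{\la+\nu}].\]
For every $d\in\BZ$, a class involves only the $X_\la$ with $|\la|\le d$ if and only if its character involves only the $e^\nu$ with $|\nu|\le d$.

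(P3) The object $V=X_{\eps_1}$ has character $1+\sum e^{\pm\eps_i}+\sum e^{\pm\delta_j}$. The object $X_{2\eps_1}$ occurs exactly once in $V\otimes V$, and $\beta_{V,V}$ acts on it by $Q$.
\end{defn}

\begin{thm}\label{geom}
For $\kappa\notin\BQ$, $\CC_\kappa$ is a Pieri category with parameter $Q=\exp(2\pi\sqrt{-1}\kappa)$. For steep $\la$ and $i>0$ we have $\Hom_{\CD_\kappa}(X_\la,X_\la[i])=0$.
\end{thm}

\begin{prop}\label{quantum}
The categories $\Rep_q^\heartsuit(\SOSp(2n+1|2k))$ and $\Rep_q^\heartsuit(\SOSp(2k+1|2n))$ are Pieri categories, with parameters $q^2$ and $-q^2$ respectively.
\end{prop}

\begin{thm}\label{unique}
Any two Pieri categories with the same parameter are braided equivalent, by an equivalence that preserves $\ch$.
\end{thm}

\section{The geometric category}\label{geometry}

Until~\S\ref{pieri} the level $\kappa$ is arbitrary, except where stated.

\subsection{Relevant orbits}
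A point is \emph{relevant} if $\chi$ is trivial on its stabilizer. We write coweights of $G$ as $(a,\eta)\in\BZ^m\times\BZ^k$, and view $\zeta$ as a coweight of $H$. Put $v_\zeta=\sum_i t^{-\zeta_i}w_{-i}$ and $g_0=\exp(v_0)$. For $\la=(a,b;\zeta)\in\Lambda^+$ put $\eta=b+\zeta$ and
\[x_\la=t^\zeta g_0t^{(a,b)}G_\bO=\exp(v_\zeta)\,t^{(a,\eta)}G_\bO\in\Gr .\]

\begin{lem}\label{orbits}
\textup{(a)} The relevant $J$-orbits are those of the points $x_\la$.

\textup{(b)} The stabilizer of $x_\la$ in $J$ is connected.

\textup{(c)} For steep $\la$ this stabilizer is pro-unipotent, and $Jx_\la$ contains no other $x_\nu$.

\textup{(d)} If $a_m=0$ or $\zeta=0$, then $Jx_\la$ contains $t^{(a,\eta)}$.
\end{lem}

\begin{proof}
(a) Let $\fg_x$ be the Lie algebra of the stabilizer of $x$ in $G_\bF$. It is a self-dual lattice. The element $\Ad(g_0^{-1})f$ is a sum of negative root vectors, so $f\in\fg_{x_\la}$. Hence $x_\la$ is relevant.

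Conversely, let $x$ be relevant. By the Iwasawa decomposition we may assume $x=\exp(v)t^{(a,\eta)}$, with $v\in M_\bF$ and $\eta$ a partition. Put $L=t^\eta M_\bO$. The $J$-orbit depends only on the class of $v$ modulo $M_\bO+t^{a_m}L$.

Relevance provides an element $\phi\in\fg_x\cap(f+(\on{Lie}J)^\perp)$. Thus $\phi_{<-2}=0$ and $\phi_{-2}=f$, while $\phi_{-1}$ and the $\fh$-component $\phi_\fh$ are integral. Since $\on{ad}f\colon\fg_1\to\fg_{-1}$ is bijective, we can act by $U^\flat$ to make $\phi_{-1}=0$.

Now $\Ad(e^{-v})\phi$ lies in the graded lattice $\Ad(t^{(a,\eta)})\fg_\bO$. Its component of degree $-2$ shows that $a$ is a partition. Its $\fh$-component is $\phi_\fh$ plus a nonzero multiple of $v^2$, so $v^2\in\Sym^2M_\bO+\Sym^2L$. The coefficients of $w_{\pm i}^2$ then show that $v\in M_\bO+L$.

The group $H_\eta=H_\bO\cap t^\eta H_\bO t^{-\eta}$ surjects onto the automorphism group of the finite $\bO$-module $(M_\bO+L)/M_\bO$. Every orbit of that group contains a vector $v_\zeta$ such that $\zeta$ and $b=\eta-\zeta$ are partitions~\cite[Proposition 2.3]{ah}. Modulo $t^{a_m}L$ we may replace each $b_i$ by $\min(b_i,a_m)$, keeping $\eta$ fixed. We arrive at a point $x_\la$. Part (d) follows as well.

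(b) The stabilizer maps, with unipotent kernel, onto the stabilizer in $H_\eta$ of the class of $v_\zeta$ modulo $M_\bO+t^{a_m}L$. A semisimple element of $H_\eta$ is conjugate into the diagonal torus $T_H$. The stabilizer in $T_H$ of any vector in this quotient is a coordinate subtorus. So every semisimple element of the stabilizer lies in its neutral component.

(c) Here $\zeta$, $b$ and $\eta$ are strictly decreasing and positive, and $a_m>b_1$. Let $g\in H_\eta$. Then $g(0)$ is triangular. The matrix entry $g_{ij}$ taking $w_{-j}$ to $w_{-i}$ lies in $t^{\max(0,\eta_j-\eta_i)}\bO$. Hence the $w_{-i}$-coefficient of $gv_\zeta$ is $g_{ii}(0)t^{-\zeta_i}$ plus terms with smaller poles. The lattice $M_\bO+t^{a_m}L$ also contributes only smaller poles. So the orbit determines $\zeta$, and the stabilizer satisfies $g_{ii}(0)=1$.
\end{proof}

View points of $\Gr$ as lattices $\mathsf L\subset E_\bF$. Let $s(\mathsf L)$ be the least $d$ such that
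\[t^d\,e_1\wedge\dots\wedge e_m\wedge{\textstyle\bigwedge^k}M\subset{\textstyle\bigwedge^n}\mathsf L.\]
The function $s$ is $H_\bO U_\bF$-invariant. For a partition $\eta$ we have $s(t^{(a,\eta)})=\sum a_i+|\eta|$, so $s(x_\la)=|\la|$. The condition $s\le d$ is closed. The same is true in Beilinson--Drinfeld families, where the bounds at colliding points add up.

\subsection{Finite-dimensional models}
Let $S$ be an affine variety and $p\in\mathcal O(S)[t]$ a monic polynomial. Let $\bO_p$ be the $p$-adic completion of $\mathcal O(S)[t]$, and let $\Gr_S$ be the corresponding Beilinson--Drinfeld Grassmannian. Define $\chi$ using the sum of residues. Put
\[\fn_p=\bigoplus_i p^{1-i}\fg_i(\bO_p),\qquad N_p=\exp\fn_p,\qquad K_p=H(\bO_p)N_p .\]
The group $N_p$ is the conjugate by $p^{-h}$ of the congruence subgroup of level $p$. We have $[\fn_p,\fn_p]\subset p\fn_p$, and $\chi$ is a character of $K_p$.

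\begin{lem}\label{exchange}
Let $u$ be monic and $u^{12m}\mid p$. The $!$-averaging and $*$-averaging functors from $(N_p,\chi)$-equivariant to $(N_{pu},\chi)$-equivariant twisted $D$-modules on $\Gr_S$ agree up to a shift. The suitably shifted functor is $t$-exact and fully faithful, and its image is closed under subquotients. It commutes with $H(\bO_p)$ and with nearby cycles along $S$.
\end{lem}

\begin{proof}
Put $\mathfrak a=\fn_p+\fn_{pu}$ and $\mathfrak d=\fn_p\cap\fn_{pu}$. Then $u^{4m}\fn_p\subset\mathfrak d\subset\mathfrak a\subset u^{-4m}\fn_p$, so $[\mathfrak a,\mathfrak a]\subset\mathfrak d$. Also $\chi([\mathfrak a,\mathfrak d])=0$.

The form $\chi([\,,])$ pairs the summand of degree $i\ge2$ of $\fn_{pu}/\mathfrak d$ with the summand of degree $2-i$ of $\fn_p/\mathfrak d$. Since $\on{ad}f$ is injective on $\fg_i$, it gives a surjection of vector bundles $\fn_p/\mathfrak d\to(\fn_{pu}/\mathfrak d)^*$. Choose a complement to the kernel.

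Our functor first forgets equivariance down to this complement. This step is fully faithful, with image closed under subquotients, because the groups are unipotent. It then passes between two transversal Lagrangian subgroups of a Heisenberg group. That step is a Fourier transform, hence an equivalence, exact after a shift, whose $!$- and $*$-versions agree. Agreement of the two versions gives the compatibility with nearby cycles.
\end{proof}

Write $K_j=K_{t^j}$ and $\sD_j=D_\kappa(\Gr)^{K_j,\chi}$. We only use even $j\ge24m$, so all shifts in the functors $\sD_j\hookrightarrow\sD_{j+2}$ are even.

We have $K_j=(K_j\cap J)K_j^-$, where $K_j^-$ is the part of $N_{t^j}$ of degree $\le0$. The groups $K_j\cap J$ exhaust $J$, and the groups $K_j^-$ shrink to $1$. As in~\cite[\S2]{r}, it follows formally from Lemma~\ref{exchange} that $\sD=\on{colim}_j\sD_j$. The same holds without $H$-equivariance. So $\CD_\kappa$ is the union of the subcategories of bounded coherent complexes in the $\sD_j$.

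\subsection{Irreducibles}\label{irreducibles}
By Lemma~\ref{exchange}, $\CD_\kappa$ inherits a bounded $t$-structure from the $\sD_j$.

For $j$ large, $K_j^-$ fixes $x_\la$. Then $K_jx_\la\subset Jx_\la$, and the stabilizer in $K_j$ is connected, with the same reductive quotient as the stabilizer in $J$. So the orbit carries at most one irreducible equivariant twisted local system. If it carries one, we call $\la$ a label. We then write $\Delta_\la$ and $X_\la$ for the $!$-extension and the minimal extension, with the perverse normalization. They do not depend on $j$. For $\kappa=0$ every $\la$ is a label. That different labels give different orbits is shown in~\S\ref{pieri}; until then we only use Lemma~\ref{orbits}(c).

\begin{prop}\label{simples}
Objects of $\CC_\kappa$ have finite length, and the irreducibles are the $X_\la$. The constituents $X_\nu$ of $\Delta_\la$ satisfy $|\nu|\le|\la|$. Each finite-dimensional $K_j$-stable subvariety of $\Gr$ contains finitely many relevant $K_j$-orbits.
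\end{prop}

\begin{proof}
A nonzero object of $\sD$ has a nonzero $!$-fiber at some geometric point, and this point is relevant. Lemma~\ref{orbits}(a) holds over any algebraically closed extension of $\BC$. Hence the $!$-averages of the delta functions at the $x_\la$ are compact generators of $\sD$. Each is zero or a finite extension of shifts of $\Delta_\la$.

Let $X\in\sD_j$ be irreducible and holonomic. Forget its $H$-equivariance and $!$-average back. The result is compact, and it is a finite extension of shifts of $X$. In some $\sD_{j'}$ it is therefore a retract of a finite extension of shifts of objects $\Delta_\la$. Its $*$-fibers vanish outside the orbits $K_{j'}x_\la$, so $X$ is one of the $X_\la$.

At level $0$, every relevant $K_j$-orbit gives such an $X$. So there are countably many relevant orbits. The relevant locus in a finite-dimensional subvariety is constructible, so it consists of finitely many orbits. Consequently all coherent objects are holonomic. The bound on $|\nu|$ holds because $s\le|\la|$ is a closed condition.
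\end{proof}

\subsection{Fusion}
Let $\xi=\frac12h+(0;\frac12,\dots,\frac12)$, a cocharacter of the adjoint group. It normalizes $K_p$, scales $\chi$ with weight one, and fixes every $x_\la$. Let $K_p\rtimes\BG_m$ act on $\Gr_S\times\BA^1$. Here $K_p$ translates $\BA^1$ through $\chi$, and $\BG_m$ acts by $\xi$ and by dilations.

Fourier transform along $\BA^1$ identifies the $(K_p,\chi)$-equivariant category with a quotient category, the \emph{Kirillov model}~\cite{g2}. Namely, we take $K_p\rtimes\BG_m$-equivariant objects on $\Gr_S\times\BA^1$ modulo those that are constant along $\BA^1$. The identification is $t$-exact and commutes with nearby cycles along $S$. It turns external products into convolution along $\BA^1$.

If $\mathbb O$ is a relevant $K_j$-orbit, then $\mathbb O\times\BA^1$ consists of two $K_j\rtimes\BG_m$-orbits. By Proposition~\ref{simples}, objects of $\CD_\kappa$ are thus represented by regular holonomic complexes. We may therefore work with constructible sheaves.

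Take $S=\BA^I$ and $p=\prod_{i\in I}(t-x_i)^{j_i}$. Let $S^\circ$ be the complement of the diagonals. Over $S^\circ$ both $\Gr_S$ and $K_p$ factorize. So objects $Z_i\in\CD_\kappa\cap\sD_{j_i}$ give an equivariant sheaf $\CF=\boxtimes Z_i$, which is a constant family over $S^\circ$.

For $s_0\in S$, let $\Psi_{s_0}\CF$ be its nearby cycles. They are formed using the universal cover of the intersection of $S^\circ$ with a small ball around $s_0$; this cover is contractible. For two points we put
\[Z_1\star Z_2=\Psi_0(Z_1\boxtimes Z_2).\]
This product is $t$-exact. By Lemma~\ref{exchange} it does not depend on the $j_i$.

For more points we can first take nearby cycles $\Psi'$ along a partial diagonal, which fuses some of the factors, and then let the remaining points collide. Restriction of sections gives a comparison map $\Psi_0\CF\to\Psi_0\Psi'\CF$.

\begin{lem}\label{assoc}
The comparison maps are isomorphisms in the Kirillov model.
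\end{lem}

\begin{proof}
Embed the support of $\CF$ equivariantly in $P_0\times\BA^1\times S$, where $P_0$ is a finite-dimensional Grassmannian of subspaces in a quotient of two lattices. Let $P$ be the circle bundle of $\CL$ over $P_0$. Twisted sheaves become ordinary sheaves on $P\times\BC\times S$.

For $s\in S$, consider the covectors on $P\times\BC$ that lie over the support, annihilate the circle and the orbits of $K_p\rtimes\BG_m$, and have nonzero $\BC$-component. Denote this set by $\Xi_s$. Its covectors lie over relevant orbits. So $\Xi_s$ is contained in a finite union of conormal bundles, and is isotropic.

For $a_0\in\BC$ and a positive real analytic function $g$ on $P$, consider the compact set
\[B=\{(y,a)\in P\times\BC:\ |a-a_0|\le g(y)\}.\]
Call $B$ \emph{good} if no conormal to $\partial B$ lies in $\Xi_0$. By the microlocal Bertini--Sard theorem~\cite[Proposition 8.3.12]{ks}, all multiples of $g$ outside a discrete set give good sets.

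Let $B$ be good. Nonzero conormals to $\partial B$ have nonzero $\BC$-component, and annihilating the orbits is a closed condition in the family. By compactness, these conormals avoid $\Xi_s$ for all $s$ near $0$. The same holds for small dilations of $B$. The sheaf $\CF$ is equivariant and non-characteristic over $S^\circ$. Hence $R\Gamma(B,\CF_s)$ is a local system on $S^\circ$ near $0$, unchanged by small dilations of $B$.

It follows that $R\Gamma(B,\Psi_{s'}\CF)$ is a fiber of this local system for every $s'$ near $0$, and so is $R\Gamma(B,\Psi_0\Psi'\CF)$. The cone $\CG$ of the comparison map therefore satisfies $R\Gamma(B,\CG)=0$ for all good $B$.

Let $y\in P$, and let $D$ be a closed disc centered at $a_0$. Both $P\times\{a_0\}$ and its union with $\{y\}\times D$ are decreasing intersections of good sets. Hence $R\Gamma(\{y\}\times D,\CG)\simeq\CG_{(y,a_0)}$. By equivariance, $\CG$ is locally constant on $\{y\}\times\BC$ away from at most one point. Taking $D$ to contain that point and to be centered elsewhere, we see that $\CG$ is constant along $\BC$.
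\end{proof}

Thus the $I$-fold fusion is a local system of functors on $S^\circ$, compatible with collisions of points. The comparison maps are transitive. This gives the associativity constraint and the braiding, with the pentagon and hexagon identities. The braiding is the half-monodromy.

\begin{lem}\label{twist}
$\CD_\kappa$ has a twist $\vartheta$. For a suitable choice of orientation it acts on $\Delta_\la$ and $X_\la$ by $Q^{C(\la)}$, where $Q=\exp(2\pi\sqrt{-1}\kappa)$.
\end{lem}

\begin{proof}
Let $z\in\BG_m$ act by loop rotation composed with $\xi(z)$. This action normalizes $K_j$ and preserves $\chi$. The objects $\Delta_\la$ are monodromic, hence so are all objects. Let $\vartheta$ be the monodromy. The action extends to $\Gr_S$ and dilates $S$, which gives $\vartheta_{X\star Y}=\beta^2_{X,Y}(\vartheta_X\star\vartheta_Y)$.

Composing with $z^{-\zeta}\in H$ does not change the monodromy of an $H$-equivariant object. The new one-parameter group commutes with $\exp(v_\zeta)$ and fixes $x_\la$. Loop rotation composed with a cocharacter $y$ acts on the fiber of $\CL$ at $t^\mu$ with weight $\sum(\mu_i^2+2y_i\mu_i)$, up to an overall sign. For $\mu=(a,\eta)$ and $y=\xi-\zeta$ this sum is~\eqref{casimir}.
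\end{proof}

The stabilizers of $x_0$ and $x_{\eps_1}$ have the semisimple group $H$ as reductive quotient. So $0$ and $\eps_1$ are labels. Put $\one=X_0=\Delta_0$ and $V=X_{\eps_1}$.

\begin{lem}\label{unit}
\textup{(a)} The object $\one$ is a unit for $\star$.

\textup{(b)} For $\kappa\notin\BQ$, the object $X_{2\eps_1}$ occurs exactly once in $V\star V$, and the braiding acts on it by $Q$.
\end{lem}

\begin{proof}
Let $\mu$ be $0$ or $\eps_1$. Consider the section $((t-x_1)(t-x_2))^\mu$ of $\Gr_{\BA^2}$, with $j_1=j_2$ large. Its $K_p$-orbit is an affine space bundle over $\BA^2$. It is closed in the family of $U_\bF$-orbits of the section, hence locally closed in $\Gr_{\BA^2}$. The sheaf $X_\mu\boxtimes X_\mu$ is supported on its closure.

Along the section, $\CL$ has a symmetric trivialization that is regular on the diagonal. It differs from the factorized trivialization by $(x_1-x_2)^{\pm2(\mu,\mu)}$. So on the orbit our sheaf is a symmetric rank one object, smooth over $\BA^2$, tensored with $(x_1-x_2)^{\pm2\kappa(\mu,\mu)}$. Hence $X_{2\mu}$ occurs exactly once in $X_\mu\star X_\mu$.

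Take $\mu=\eps_1$. There is no Koszul sign, because $\dim K_jx_{\eps_1}=\dim K_jx_0+2n$ is even. So the half-monodromy is $Q^{\pm1}$. Its square is $Q^{C(2\eps_1)-2C(\eps_1)}=Q^2$. This proves (b).

Take $\mu=0$. The support of $\one\star\one$ satisfies $s\le0$, so $\one\star\one\simeq\one$.

Now let $Y\in\sD_j$ be in the heart. Place it at the point $0$, and view it as a constant family on the Grassmannian for the points $\{x,0\}$. Let $\CF$ be its $!$-average from $K_{t^j}$ to $K_p$, where $p=(t-x)^jt^j$. This family equals $\one\boxtimes Y$ for $x\ne0$, and its $*$-fiber at $x=0$ is $Y$.

The averaging is along affine spaces. By Artin's theorem $\CF$ lies in perverse degrees $\ge0$, and so do its vanishing cycles. Thus the natural map $Y\to\one\star Y$ is injective. By associativity, $\one\star(\one\star Y)\simeq\one\star Y$. Comparing lengths, we see that $\one\star-$ kills the cokernel of this map. The cokernel embeds in its own fusion with $\one$, so it is zero. By d\'evissage, $Y\to\one\star Y$ is an isomorphism on all of $\CD_\kappa$.
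\end{proof}

This proves Theorem~\ref{main}(a).

\subsection{Hecke operators at level zero}
Let $\kappa=0$. The group $G_\bF$ acts on $\mathsf M=D(G_\bF)^{U^\flat,\chi}$ on the right. The group $H_\bF$ acts on $\mathsf M$ with the metaplectic twisting~\cite{ll,bdfrt}. Concretely, $g\in H_\bF$ acts by left translation, which replaces the lattice $M_\bO$ in the definition of $U^\flat$ by $gM_\bO$. This is followed by the Fourier transform back to $M_\bO$.

The category $\sD$ consists of the $G_\bO\times H_\bO$-equivariant objects of $\mathsf M$. By the Satake equivalence~\cite{mv} and its metaplectic version~\cite{l}, representations $\CS$ of $\on{SO}(2n+1)\times\Sp(2k)$ act on $\CD_0$. We write this action as $Y\mapsto Y*\CS$. The character $\ch\CS$ lies in $\BZ[\Lambda]^W$. Its coefficients are the Euler characteristics of the Satake sheaf on the semi-infinite orbits.

\begin{lem}\label{hecke}
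\textup{(a)} $(\one*\CS)\star Y\simeq Y*\CS$.

\textup{(b)} If $\CS$ is irreducible of highest weight $\mu$, then $\one*\CS$ is supported on $\{s\le|\mu|\}$.

\textup{(c)} There are classes $w_\la=\pm[\Delta_\la]$ such that $w_\la*\CS=\sum_\nu(\ch\CS)_\nu w_{\la+\nu}$ for steep $\la$.
\end{lem}

\begin{proof}
(a) On the family with the points $\{x,0\}$, let $T$ be the Hecke functor of $\CS$ at the moving point $x\in\BA^1$. For the group $H$ its definition uses only the Weil representation of the finite-dimensional space $(t-x)^{-N}M[t]/(t-x)^NM[t]$, for some $N$. So it makes sense for all $x$, including $x=0$.

The kernel of $T$ has proper support and is locally constant in $x$. Hence $T$ is $D(\BA^1)$-linear, and it has a $D(\BA^1)$-linear right adjoint given by the dual kernel. Therefore $T$ commutes with the $*$- and $!$-extensions from $x\ne0$, and with tensoring by local systems on the base. So it commutes with nearby cycles. Apply this to $\one\boxtimes Y$ and use Lemma~\ref{unit}(a).

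(b) A $G$-modification of type $(a,b)$ changes $s$ by at most $|(a,b)|$. An $H$-modification of type $\zeta$ preserves $a$, and changes $|\eta|$ by at most $|\zeta|$.

(c) Let $M_\pm$ be the span of the $w_{\pm i}$. Let $B_H\subset H$ be the standard Borel subgroup, and let $B^-\subset G$ be the opposite standard Borel subgroup. Put $R=B_H\ltimes\exp(M_+\oplus\fg_{\ge2})$. Since $[\on{Lie}T_H,v_0]=M_-$, the map $R\times B^-\to G$, $(r,b)\mapsto rg_0b$, is \'etale at the identity. Denoting first congruence subgroups by the subscript $1$, we get $g_0G_1=R_1g_0B_1^-$.

Describe $\mathsf M$ using the lattice $M^\circ=t^{-1}M_+(\bO)\oplus tM_-(\bO)$ in place of $M_\bO$. Let $\delta^\circ\in\mathsf M$ be the average of the constant sheaf on $g_0G_1$. It is invariant under a congruence subgroup of $G_\bO\times H_\bO$. Let $\mathsf W_\la$ be the $G_\bO\times H_\bO$-average of the translate $\delta^\circ*t^\la$.

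Let $\la$ be steep. The set $t^\zeta g_0G_1$ is invariant under $\exp(t^\zeta tM_-(\bO))$, and the other summand of $t^\zeta M^\circ$ lies in $M_\bO$. So, up to a shift, $\mathsf W_\la$ is the $(J,\chi)$-average of the constant sheaf on
\[t^\zeta g_0G_1t^{(a,b)}G_\bO/G_\bO=t^\zeta R_1t^{-\zeta}\cdot x_\la .\]
The group $t^\zeta R_1t^{-\zeta}$ is a pro-unipotent subgroup of $J$ on which $\chi$ is trivial. By Lemma~\ref{orbits}(c), $\mathsf W_\la$ is a shift of $\Delta_\la$. Put $w_\la=[\mathsf W_\la]$.

We have $\mathsf W_\la*\CS=\delta^\circ*t^\la*\CS$. Stratify the support of $\CS$ by the orbits $S^\nu$ of the maximal unipotent loop subgroup of $G_\bF\times H_\bF$ that $t^\la$ contracts. For steep $\la$, conjugation by $t^\la$ moves the bounded part of this subgroup that we need into the congruence subgroup fixing $\delta^\circ$. The stratum $S^\nu$ therefore contributes $\mathsf W_{\la+\nu}\otimes H^\bullet_c(S^\nu,\CS)$.
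\end{proof}

\subsection{The Pieri rule}\label{pieri}
By Lemma~\ref{hecke}(a,c), the map $\ch\CS\mapsto[\one*\CS]$ from $\BQ[\Lambda]^W$ to $\sK(\CD_0)_\BQ$ is injective. By (b), it sends the elements involving only weights of size $\le d$ into the span of the $[\Delta_\la]$ with $|\la|\le d$. The dimension of this span is at most that of the source. So the map is bijective on these subspaces. In particular, the orbits $Jx_\la$ are pairwise distinct.

Let $\sch\colon\sK(\CD_0)_\BQ\to\BQ[\Lambda]^W$ be the inverse map. For every class $x$ and for steep $\la$ we have
\begin{equation}\label{signed}
x\star w_\la=\sum_\nu\sch(x)_\nu\,w_{\la+\nu}.
\end{equation}

\begin{lem}\label{euler}
For every $\kappa$, the embedding $\sK(\CD_\kappa)\to\sK(\CD_0)$, $[\Delta_\la]\mapsto[\Delta_\la]$, respects fusion.
\end{lem}

\begin{proof}
In the Kirillov model, attach to an object the function given by the Euler characteristics of its stalks. We take this function modulo functions pulled back from $\Gr$. It determines the class of the object, since the $\Delta_\la$ have stalks on disjoint orbits.

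The function of $\Delta_\la$ does not depend on $\kappa$. Indeed, over a point of the orbit the sheaf on $\BA^1$ is either a delta function or a shifted Kummer sheaf, and their functions differ by a constant.

Convolution along $\BA^1$, averaging and nearby cycles act on these functions by rules that do not depend on the twisting. For nearby cycles, the rule is integration over the Milnor fiber against the Euler characteristic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
Let $\kappa\notin\BQ$. The torus $T_H$ acts on the fiber of $\CL$ at $t^{(a,\eta)}$ by the character $\pm2\eta$. By Lemma~\ref{orbits}(d), a label with $a_m=0$ or $\zeta=0$ must have $\eta=0$. Steep weights are labels by Lemma~\ref{orbits}(c).

For steep $\la$, all constituents of $\Delta_\la$ have twist $Q^{C(\la)}$. Lemma~\ref{isolation} then shows that $\Delta_\la=X_\la$. Hence $\Hom^\bullet(X_\la,X_\la)$ is the equivariant cohomology of a point for the pro-unipotent stabilizer, which is $\BC$. Similarly $\Ext^1(\one,\one)=H^1_H(\on{pt})=0$. This gives (P1) and the last assertion of the theorem.

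By~\eqref{signed} and Lemma~\ref{euler}, for $X\in\CC_\kappa$ and steep $\la$ we have
\[[X\star X_\la]=\sum_\nu\pm\sch(X)_\nu[X_{\la+\nu}],\]
where the signs depend only on $\la$ and $\nu$. The left side is the class of an object of the heart. So the multiplicities are $\ch(X)_\nu:=|\sch(X)_\nu|$. They are $W$-invariant and independent of $\la$. Extend $\ch$ additively. The characters $\ch$ and $\sch$ of any class have the same support, which gives (P2).

By Lemma~\ref{unit}(b), it remains to find $\ch V$. The only other label of size $\le1$ is $0$, and it has a different twist. So $V=\Delta_{\eps_1}$. Let $\CS_G$ and $\CS_H$ be the vector representations of $\on{SO}(2n+1)$ and $\Sp(2k)$.

The metaplectic sheaf $\CS_H$ is a clean extension from the minimal nontrivial orbit (see~\cite{l}, \cite[\S2]{bft2}). Hence $[\one*\CS_H]=n_1[\Delta_{\delta_1}]$ for an integer $n_1$.

The sheaf $\CS_G$ is the shifted constant sheaf on the minimal Schubert variety $Z$. Up to a shift, the stalk of $\one*\CS_G$ at $y$ is $H_c^\bullet(U^\flat y\cap Z,e^\chi)$. Its Euler characteristic can be computed on the $T_H$-fixed locus. For $y=t^{\delta_1}\in Jx_{\delta_1}$, this locus is a single point. For $y=x_0$, it is the cone $\BC^m/\{\pm1\}$ of points $\exp(t^{-1}u^2)$, where $u=\sum_{i=1}^mu_ie_i$, and $\chi$ is proportional to $u_m^2$. All fibers of $\chi$ on this cone have Euler characteristic $1$, so the result is $0$. Thus
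\[[\one*\CS_G]=n_0[\Delta_{\eps_1}]\pm[\Delta_{\delta_1}]\]
for an integer $n_0$. Both $n_0$ and $n_1$ are nonzero, by the injectivity above. We get $\sch V=n_0^{-1}(\ch\CS_G\pm n_1^{-1}\ch\CS_H)$. Its coefficients are integers, so $n_0,n_1\in\{\pm1\}$. This proves (P3).
\end{proof}

\section{Recognition of Pieri categories}\label{recognition}

Let $\CC$ be a Pieri category with parameter $Q$. By (P2), $\ch$ is injective and multiplicative. For any $X$ and for steep $\la$, the object $X\otimes X_\la$ is semisimple. Indeed, its non-isomorphic constituents have different twists, and they have no self-extensions.

\subsection{The skein relation}\label{skein section}
Put $\sigma=\beta_{V,V}$, $z=Q-Q^{-1}$, $\tau=Q^{-4m}$ and $\Phi=\sigma-\sigma^{-1}-z$.

Number the factors $V$ in $V^{\otimes d}\otimes X_\la$ from right to left. Let $\sigma_i$ be the braiding of the factors $i$ and $i+1$. Let $Y_i$ be the double braiding of the $i$-th factor with everything to its right. Then $Y_{i+1}=\sigma_iY_i\sigma_i$.

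For steep $\la$, the space $\Hom(X_{\la+\gamma},V^{\otimes d}\otimes X_\la)$ has a basis indexed by \emph{paths}. These are the sequences $(\nu_1,\dots,\nu_d)$ of weights of $V$ with sum $\gamma$. On this basis $Y_i$ acts by
\[Q^{C(\la+\nu_1+\dots+\nu_i)-C(\la+\nu_1+\dots+\nu_{i-1})-2m}.\]
Different paths have different joint eigenvalues. Let $y_\nu$ be the eigenvalue of $Y_1$ when $\nu_1=\nu$. For $d=2$, denote the above space by $\sH_\gamma$.

Suppose $\gamma=\nu+\nu'$ with $\nu\ne\pm\nu'$. Then $\sH_\gamma$ is two-dimensional, with $Y_1=\on{diag}(y_\nu,y_{\nu'})$ and $Y_2=\on{diag}(y_{\nu'},y_\nu)$. If $\sigma$ were triangular, $y_\nu/y_{\nu'}$ would be an eigenvalue of $\sigma^2$. This is impossible for steep $\la$. So
\begin{equation}\label{offdiag}
\text{both off-diagonal entries of $\sigma$ on $\sH_{\nu+\nu'}$ are nonzero.}
\end{equation}
Comparing these entries in $Y_1\sigma=\sigma^{-1}Y_2$ gives $\det\sigma=-1$.

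On $\sH_0$, index the paths $(\nu,-\nu)$ by $\nu$. Here $Y_2Y_1=\vartheta_V^{-2}=\tau$, that is, $\sigma Y_1=\tau Y_1^{-1}\sigma^{-1}$. In terms of matrix entries, with $I$ the identity matrix, this reads
\begin{equation}\label{zero}
(y_\mu y_\nu-\tau)\,\sigma_{\mu\nu}=-\tau\,(zI_{\mu\nu}+\Phi_{\mu\nu}).
\end{equation}
The factor $y_\mu y_\nu-\tau$ vanishes only for $\mu=\nu=0$. In particular, $\Phi_{00}=-z\ne0$.

\begin{prop}\label{skein}
The object $V$ is self-dual. There are duality maps $\iota\colon\one\to V\otimes V$ and $\pi\colon V\otimes V\to\one$ such that, with $e=\iota\pi$,
\[\sigma-\sigma^{-1}=z(1-e),\qquad\sigma\iota=r^{-1}\iota,\qquad\pi\sigma=r^{-1}\pi,\qquad r=\pm Q^{2m}.\]
\end{prop}

\begin{proof}
The constituents of $V\otimes V$ have size at most $2$. By (P1), their labels are among $2\eps_1,\omega,\eps_1,0$. Here $\omega=\eps_1+\eps_2$ if $m\ge2$, and $\omega=\eps_1+\delta_1$ if $m=1$; for $n=1$ we omit $\omega$. The corresponding eigenvalues of $\sigma^2$ are $Q^2,Q^{-2},Q^{-2m},Q^{-4m}$.

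On $\sH_{2\eps_1}$ we have $\sigma^2=Y_2/Y_1=Q^2$. So $X_{2\eps_1}$ has the weight $2\eps_1$, and $\sigma=Q$ there by (P3).

On a two-dimensional space $\sH_{\nu+\nu'}$, the eigenvalues of $\sigma^2$ are inverse to each other. So one of them is $Q^2$, and the eigenvalues of $\sigma$ are $Q$ and $-Q^{-1}$. For $\nu+\nu'=\eps_1+\eps_2$, the second eigenvalue must come from $X_\omega$.

Thus $\Phi$ vanishes on $\sH_{2\eps_1}$, $\sH_{\eps_1+\eps_2}$ and $\sH_{\eps_1}$. Every nontrivial constituent of $V\otimes V$ has one of these three weights. Hence the image of $\Phi$ has only trivial constituents. The eigenspace of $\vartheta$ in $V\otimes V$ with eigenvalue $1$ is a direct summand and a multiple of $\one$. It contains the image of $\Phi\ne0$.

Choose $\iota$ and $\pi$ with $\pi\iota=1$. Suppose that all zigzags $(\pi'\otimes1)(1\otimes\iota')$, for all $\iota',\pi'$, vanish. By naturality of the braiding,
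\[(1\otimes\sigma^{\pm1})(\iota\otimes1)=(\sigma^{\mp1}\otimes1)(1\otimes\iota).\]
So $(\pi\otimes1)(1\otimes\sigma^{\pm1})(\iota\otimes1)=0$. Also $(\pi\otimes1)(1\otimes\Phi)(\iota\otimes1)=0$, since $\Phi$ is a sum of maps $\iota'\pi'$. Together these give $z=0$, a contradiction.

As $V$ is irreducible, we can now choose new $\iota,\pi$ with $(\pi\otimes1)(1\otimes\iota)=1$. The opposite zigzag is then a nonzero idempotent, so it equals $1$. Thus $V$ is self-dual, and $\one$ occurs exactly once in $V\otimes V$.

It follows that $\sigma$ acts on $\iota$ and $\pi$ by a scalar $r^{-1}$ with $r^{-2}=\tau$, and that $\Phi=we$ for a scalar $w$. Rotation by a quarter turn exchanges $\sigma$ with $\sigma^{-1}$ and $1$ with $e$. Applying it to $\sigma-\sigma^{-1}=z+we$ gives $w=-z$.
\end{proof}

\begin{lem}\label{bubbles}
For steep $\la$, the diagonal entries $e_{\nu\nu}$ of $e$ on $\sH_0$ are nonzero. They are determined by the $y_\nu$, $\tau$ and the product $zr$.
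\end{lem}

\begin{proof}
By adjunction, $\iota$ and $\pi$ have nonzero components along every path $(\nu,-\nu)$. So $e_{\nu\nu}\ne0$. From $\Phi_{00}=-z$ we get $e_{00}=1$.

The matrix $e$ has rank one, so $e_{\mu\nu}e_{\nu\mu}=e_{\mu\mu}e_{\nu\nu}$. For $\mu\ne0$, substitute~\eqref{zero} in $(\sigma e)_{\mu\mu}=r^{-1}e_{\mu\mu}$ and divide by $e_{\mu\mu}$. We obtain
\[\sum_\nu\frac{e_{\nu\nu}}{y_\mu y_\nu-\tau}=\frac1{y_\mu^2-\tau}+\frac1{\tau zr}.\]
This is a linear system for the $e_{\nu\nu}$ with $\nu\ne0$. Its matrix is a Cauchy matrix, hence invertible.
\end{proof}

\subsection{Tensor powers}

\begin{lem}\label{powers}
Let $\la$ be steep and $d\in\{|\la|,|\la|+1\}$. The generalized eigenspace of $\vartheta$ in $V^{\otimes d}$ with eigenvalue $Q^{C(\la)}$ is a nonzero multiple of $X_\la$.
\end{lem}

\begin{proof}
By (P2), the constituents of $V^{\otimes d}$ have size at most $d$. By Lemma~\ref{isolation} and (P1), the eigenspace is a multiple of $X_\la$. Since $X_\la$ occurs in $V\otimes X_\la$, it suffices to find $X_\la$ in some $V^{\otimes d'}$ with $d'\le|\la|$.

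Identify classes with their characters. Let $A_d\subset\BQ[\Lambda]^W$ be the span of the constituents of the $V^{\otimes d'}$ with $d'\le d$. Then $A_dA_{d'}\subset A_{d+d'}$. Each $A_d$ is stable under the operator $\Omega\colon[X_\mu]\mapsto C(\mu)[X_\mu]$. Define a bilinear operation by $\Gamma(e^\mu,e^\nu)=(\mu,\nu)e^{\mu+\nu}$. We claim that
\begin{equation}\label{laplace}
\Omega([V][X])-[V]\,\Omega[X]-[X]\,\Omega[V]=2\Gamma([V],[X]).
\end{equation}

We may assume that $X$ is irreducible. For steep $\mu$, take determinants on $\Hom(X_{\mu+\gamma},V\otimes X\otimes X_\mu)$ in the identity
\[\beta^2_{V,X\otimes X_\mu}=(\beta_{X,V}\otimes1)(1\otimes\beta^2_{V,X_\mu})(\beta_{V,X}\otimes1).\]
The determinant of $\beta^2_{V,X}$ is $Q$ raised to the coefficient of $e^\gamma$ on the left side of~\eqref{laplace}. Each pair of weights $\nu$ of $V$ and $\nu'$ of $X$ with sum $\gamma$ contributes
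\[C(\mu+\gamma)-C(\mu+\nu')-C(\mu+\nu)+C(\mu)=2(\nu,\nu')\]
to the exponent in the ratio of the other two determinants. Since $Q$ is not a root of unity, \eqref{laplace} follows.

Put
\[p_d=\sum_i\big(e^{d\eps_i}+e^{-d\eps_i}\big)-(-1)^d\sum_j\big(e^{d\delta_j}+e^{-d\delta_j}\big).\]
Then $p_1=[V]-1$ and $\Gamma(p_1,p_d)=d(p_{d+1}-p_{d-1})$. By~\eqref{laplace} and induction, $p_d\in A_d$.

Let $u_i=e^{\eps_i}+e^{-\eps_i}$ and $v_j=e^{\delta_j}+e^{-\delta_j}$. It follows that $A_d$ contains $\sum u_i^d-\sum(-v_j)^d$. By~\cite{s}, these power sums generate the algebra of supersymmetric polynomials. This algebra consists of the $S_n\times S_k$-invariant polynomials that become independent of $u_1$ after substituting $v_1=-u_1$. It contains all invariant multiples of $\mathsf p=\prod_{i,j}(u_i+v_j)$.

Hence $\mathsf p\cdot[X_\mu]\in A_{|\mu|+nk}$. The polynomial $\mathsf p$ lies in $A_{nk}$, so for steep $\mu$ this product equals $\sum\mathsf p_\nu[X_{\mu+\nu}]$. The weight $\nu=k(\eps_1+\dots+\eps_n)$ has size $nk$ and coefficient $\mathsf p_\nu=1$. Take $\mu=\la-\nu$.
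\end{proof}

\subsection{Affine tangles}
Let $\CT$ be the Karoubi envelope of the category of framed unoriented tangles modulo the relations of Proposition~\ref{skein}. This is the Kauffman category with parameters $(z,r)$. Its $\Hom$ spaces are finite-dimensional. Proposition~\ref{skein} gives a braided functor $\Theta\colon\CT\to\CC$.

Call an object of $\CT$ \emph{even} if it is a summand of a sum of even tensor powers of the generator. The twist of $V^{\otimes d}$ is $Q^{2md}$ times the full twist braid. For steep $\la$, let $d\in\{|\la|,|\la|+1\}$ be even, and let $\widetilde P_\la\in\CT$ be the generalized eigenspace of this operator with eigenvalue $Q^{C(\la)}$. By Lemma~\ref{powers}, $\Theta\widetilde P_\la$ is a nonzero multiple of $X_\la$. In particular, $X_\la$ is rigid.

An \emph{affine tangle} is a morphism $V^{\otimes d}\otimes X\to V^{\otimes d'}\otimes X$ generated by tangles and $Y_1^{\pm1}$. It is natural in $X$. It lies in the image of $\Theta$ if $X$ does.

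\begin{lem}\label{affine}
Let $d+d'$ be even and $\la$ steep. Then every morphism $V^{\otimes d}\otimes X_\la\to V^{\otimes d'}\otimes X_\la$ is an affine tangle.
\end{lem}

\begin{proof}
By duality we may assume $d=0$. The space of affine tangles is stable under the $Y_i$, so it is spanned by a set of closed paths. By~\eqref{offdiag}, this set is stable under exchanging adjacent steps $\nu\ne\pm\nu'$. By Lemma~\ref{bubbles}, inserting a pair $(\nu,-\nu)$ into a path of the set for $d'-2$ gives a path of the set for $d'$.

A nonempty closed path of even length contains two opposite steps $\nu,-\nu$, possibly with $\nu=0$. Choose a closest such pair. No step between them equals $\pm\nu$, so exchanges make them adjacent. Now use induction on $d'$.
\end{proof}

Fix a steep $\mu$, and put $\widetilde P=\widetilde P_\mu$ and $P=\Theta\widetilde P$. Let $\mathcal I\subset\CT$ be the full subcategory of summands of the objects $A\otimes\widetilde P$ with $A$ even.

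\begin{prop}\label{projectives}
The functor $\Theta$ is full on $\mathcal I$. The objects $\Theta A$, $A\in\mathcal I$, are projective. Every object of $\CC$ is a quotient of one of them.
\end{prop}

\begin{proof}
Any much steeper weight $\la$ can be reached from $\mu$ by a path through steep weights: raise the first coordinate to its final value, then the second, and so on. Adding a zero step if necessary, we can make the length $d$ of the path even.

Eigenprojectors of the $Y_i$ along this path cut out a summand $P_\la\subset V^{\otimes d}\otimes P$, which is a nonzero multiple of $X_\la$. Conversely, $P$ is a retract of $V^{\otimes d}\otimes P_\la$. To see this, reverse the path one step at a time, using $\iota$, $\pi$ and $e_{\nu\nu}\ne0$. All these morphisms lie in the image of $\Theta$.

Let $\varphi\colon\Theta A\otimes P\to X$ be a morphism or an extension class, with $A$ even. By the retraction, we recover $\varphi\otimes1_P$ from $\varphi\otimes1_{P_\la}$. We then recover $\varphi$ by the zigzag identity
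\begin{equation}\label{descent}
\varphi=(1_X\otimes\on{ev}_P)\circ(\varphi\otimes1_{P^*\otimes P})\circ(1_{\Theta A}\otimes\on{coev}_P\otimes1_P).
\end{equation}
Both steps only tensor with identities and compose with tangles.

Suppose $\varphi$ is a morphism and $X=\Theta B$ with $B$ even. By Lemma~\ref{affine}, $\varphi\otimes1_{P_\la}$ lies in the image of $\Theta$ for steep $\la$. Hence so does $\varphi$.

Suppose $\varphi\in\Ext^1$. By semisimplicity, $\varphi\otimes1_{P_\la}=0$ for steep $\la$. Hence $\varphi=0$.

Finally, any $X$ is a quotient of $X\otimes X_\la^*\otimes X_\la$. The object $X\otimes X_\la$ is a sum of objects $X_{\la+\nu}$, each a summand of some $V^{\otimes d}\otimes P$ with $d$ even. The object $X_\la^*$ is a summand of an even power of $V$.
\end{proof}

\subsection{Proof of Theorem~\ref{unique}}
Let $\CC$ and $\CC'$ be Pieri categories with data $(Q,r)$ and $(Q',r')$. First assume that $(Q',r')=\epsilon(Q,r)$ for a sign $\epsilon$.

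Then $\epsilon\sigma'$ satisfies the relations with parameters $(z,r)$. So it defines a monoidal functor $\Theta'\colon\CT\to\CC'$, which is braided on even objects. Since $C$ takes even values, the numbers $y_\nu$ and the objects $\widetilde P_\la$ are the same for $\CC$ and $\CC'$. So are $\tau$ and $zr$.

We claim that $\Theta$ and $\Theta'$ have the same kernel on even objects. By duality it suffices to consider a morphism $\alpha\colon\one\to B$. We have $\Theta\alpha=0$ if and only if $\Theta\alpha\otimes1_{X_\la}=0$ for steep $\la$. By semisimplicity and Lemma~\ref{affine}, this holds if and only if every closed affine tangle obtained by composing with $\alpha$ acts on $X_\la$ by zero.

By Turaev's theorem on the Kauffman module of the solid torus~\cite{tu,gh}, a closed affine tangle is a polynomial in the elements $\pi Y_1^j\iota$. The coefficients depend only on $(z,r)$. The element $\pi Y_1^j\iota$ acts on $X_\la$ by $\sum_\nu e_{\nu\nu}y_\nu^j$. By Lemma~\ref{bubbles}, this scalar is the same in $\CC$ and $\CC'$. (The sign $\epsilon$ does not affect $Y_1$, since $X_\la$ is a summand of an even power of $V$.) This proves the claim.

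By Proposition~\ref{projectives}, the categories of projectives in $\CC$ and $\CC'$ are both equivalent to $\mathcal I/\ker\Theta$. These equivalences respect tensor products, associativity and braiding. Passing to cokernels, we obtain a braided equivalence $\mathsf E\colon\CC\to\CC'$.

Tensoring with a projective presentation of $\one$ shows that $\mathsf E\Theta A\simeq\Theta'A$ for all even $A$. Taking $A=\widetilde P_\la$, we get $\mathsf EX_\la\simeq X'_\la$ for steep $\la$. Hence $\mathsf E$ preserves $\ch$, and so $\mathsf EV\simeq V'$.

By the proof of Proposition~\ref{skein}, $Q$ is the eigenvalue of $\beta_{V,V}$ on the unique constituent of $V\otimes V$ that has the weight $2\eps_1$. So $Q'=Q$. That is, the case $\epsilon=-1$ never occurs.

It remains to show that $Q'=Q$ forces $r'=r$. Otherwise both values $\pm Q^{2m}$ occur with the parameter $Q$. By Proposition~\ref{quantum}, proved independently below, there is a Pieri category with parameter $-Q$. Its data are then the negative of those of $\CC$ or of $\CC'$. We have just seen that this is impossible. \qed

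\section{End of the proof}

\subsection{Proof of Proposition~\ref{quantum}}
Let $Q=q^2$ or $Q=-q^2$, according to the case. We use two standard facts about $U_q$.

First, the $R$-matrix~\cite{y} and the Casimir operator are defined on category $\mathcal O$. The twist acts on a module of highest weight $\la$ by $q^{2C(\la)}=Q^{C(\la)}$.

Second, there are Lusztig isomorphisms for odd reflections~\cite{h,ayy}. The reflection in an isotropic simple root $\alpha$ changes the highest weight of the irreducible module $L_\la$ to $\la$ or $\la-\alpha$. After finitely many reflections, any given simple root of the even part, or its half, becomes a non-isotropic simple root. It then defines a quantum $\mathfrak{sl}(2)$ or $\mathfrak{osp}(1|2)$ subalgebra.

Consequently the characters of finite-dimensional modules are $W$-invariant. If $L_\la$ is finite-dimensional, then $\la\in\Lambda^+$ and all weights of $L_\la$ have size at most $|\la|$. This gives the assertion about sizes in (P2).

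If $\la$ is steep, all the reflected highest weights remain dominant. So $L_\la$ is integrable for all these subalgebras. Its set of weights is then $W$-invariant, hence finite. Irreducible highest weight modules have no $\Lambda$-graded self-extensions.

Suppose $a_m=0$ and $\zeta\ne0$, and put $\alpha=\eps_m-\delta_1$. Then $(\la,\alpha)\ne0$, so $\la-\alpha$ is a weight of $L_\la$. It has size $|\la|+2$, so $L_\la$ is infinite-dimensional. If $\zeta=0$ and $b\ne0$, the same argument applies with $\alpha=\delta_1-\eps_{m+1}$. This proves (P1).

Let $X$ be finite-dimensional, let $\la$ be steep, and let $M_\la$ be the Verma module. The twist splits the Verma filtration of $X\otimes M_\la$, so
\[X\otimes M_\la\simeq\bigoplus_\nu M_{\la+\nu}^{\oplus\dim X_\nu}.\]
By Lemma~\ref{isolation}, every nonzero finite-dimensional quotient of $M_{\la+\nu}$ is irreducible. A singular vector in $M_\la$ has a weight with Casimir eigenvalue $C(\la)$. So the radical of $M_\la$ has no weights within a given bounded distance of $\la$. Hence every summand survives in $X\otimes L_\la$. This proves (P2).

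Finally, $V$ is the vector representation. Its highest weight vector $v$ is even in the first case and odd in the second. The braiding acts on $v\otimes v$ by $Q$, which gives (P3). \qed

\subsection{Proof of Theorem~\ref{main}}\label{end}
Part (a) was proved in~\S\ref{geometry}.

For $\kappa=1/c$ we have $\exp(2\pi\sqrt{-1}\kappa)=q^2$, and for $\kappa=1/2+1/c$ we have $\exp(2\pi\sqrt{-1}\kappa)=-q^2$. So (b) follows from Theorem~\ref{geom}, Proposition~\ref{quantum} and Theorem~\ref{unique}.

For (c), let $A$ be even, $X\in\CC_\kappa$, $i>0$, and let $\varphi\colon\Theta A\star P\to X[i]$ be a morphism in $\CD_\kappa$. For steep $\la$, the source and target of $\varphi\star1_{X_\la}$ are sums of objects $X_{\la+\nu}$ and $X_{\la+\nu'}[i]$. There are no nonzero morphisms between these. For $\nu\ne\nu'$ the twists differ, and for $\nu=\nu'$ we use Theorem~\ref{geom}.

The argument leading to~\eqref{descent} applies in $\CD_\kappa$ and gives $\varphi=0$. Thus the projective generators of $\CC_\kappa$ have no higher morphisms in $\CD_\kappa$ to objects of the heart. Since the $t$-structure is bounded, the realization functor $D^b(\CC_\kappa)\to\CD_\kappa$ is an equivalence. It is compatible with the braided structures, because both products are $t$-exact. \qed

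\end{document}
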